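# Universal codimension 2 cycles and the minimal class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth complex cubic threefold has a universal codimension 2 cycle if and only if the minimal class of its intermediate Jacobian is algebraic. Thus, for every smooth cubic threefold, unramified cohomology of degree 3 decides whether $CH_0$ is universally trivial. We also show that a universal cycle forces the minimal class to be algebraic for any rationally connected threefold with Hodge general intermediate Jacobian. Consequently very general cubic threefolds, quartic threefolds, quartic double solids and sextic double solids have no universal codimension 2 cycle. Finally, the first Künneth projector of a very general principally polarized abelian variety of dimension at least 4 is not integrally algebraic. These results answer questions of Voisin and Colliot-Thélène.

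## 1. Introduction

All varieties are smooth, projective and complex. Let $X$ be a rationally connected threefold and $(J,\theta)$ its intermediate Jacobian, of dimension $g$. A *universal codimension 2 cycle* is a cycle $Z\in CH^2(J\times X)$ whose Abel–Jacobi map $t\mapsto AJ(Z_t-Z_0)$ is the identity of $J$. It exists exactly when every normal function $B\to J$, over any base $B$, comes from a cycle on $B\times X$. The *minimal class* is $\theta^{g-1}/(g-1)!$. We call a principally polarized abelian variety (ppav) *Hodge general* if its Mumford–Tate group is $GSp_{2g}$.

Voisin asked whether a smooth cubic threefold has a universal codimension 2 cycle ([V13, Question 1.6], [V22, Question 1.13]).

### Previously known results

* $X$ has a cohomological decomposition of the diagonal if and only if three conditions hold: $H^3(X,\mathbb Z)$ is torsion free, a universal cycle exists, and the minimal class is algebraic [V17, Theorem 1.6].
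* If $H^3(X,\mathbb Z)$ is torsion free, a universal cycle exists if and only if $H^3_{nr}(X,\mathbb Q/\mathbb Z)$ is universally trivial [V15, Theorem 0.10].
* The desingularization of a very general quartic double solid with seven nodes has no universal cycle [V15, Theorem 0.9]. The proof uses $g=3$, which makes the minimal class algebraic.
* A very general cubic threefold, quartic threefold, quartic double solid or sextic double solid has no cohomological decomposition of the diagonal. See [V26, Theorem 2.7] and the references there. This does not say that the universal cycle is the condition that fails.
* For a cubic threefold, the minimal class is algebraic if and only if $CH_0$ is universally trivial [V17, Theorem 1.7]. In that case a universal cycle exists [V13].
* Engel, de Gaay Fortman and Schreieder proved that the minimal class is not algebraic on a very general ppav of dimension at least 4, nor on the intermediate Jacobian of a very general cubic threefold [EGFS, Theorems 1.1 and 1.3].
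* An abelian variety is *split* if its Künneth projector onto $H_1$ is integrally algebraic. If a cubic threefold with Hodge general $J$ has a universal cycle, then $J$ is split [V22, Theorem 1.16]. That paper leaves open whether a split abelian variety is a direct summand of a product of Jacobians.

The preprint [Ba] announces that a very general cubic threefold has no universal cycle, by way of the assertion that such a cycle would make $J$ isogenous to a Jacobian. I have not checked that argument and do not use it. Its conclusion does not imply any of Theorems A, B and C.

### New results

**Theorem A.** *Let $Y$ be any smooth cubic threefold, with intermediate Jacobian $(J,\theta)$. The following are equivalent.*

1. *$Y$ has a universal codimension 2 cycle.*
2. *$H^3_{nr}(Y,\mathbb Q/\mathbb Z)$ is universally trivial.*
3. *$\theta^4/4!$ is algebraic on $J$.*
4. *$\theta^2/2$ is algebraic on $J$.*
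5. *$CH_0(Y)$ is universally trivial.*

*All five conditions fail for a very general $Y$.*

The new implications are (1)⇒(3) and (3)⇔(4).

**Theorem B.** *Let $X$ be a rationally connected threefold with Hodge general intermediate Jacobian. If $X$ has a universal codimension 2 cycle, then the minimal class is algebraic.*

*In particular, a very general quartic threefold, quartic double solid or sextic double solid has no universal codimension 2 cycle, and its $H^3_{nr}$ is not universally trivial.*

**Theorem C.** *A Hodge general ppav is split if and only if its minimal class is algebraic, and hence if and only if it is a direct summand of a product of Jacobians.*

*In particular, a very general ppav of dimension $g\ge4$ is not split. If moreover $g$ is even, some Brauer–Severi variety over it has no universal $0$-cycle.*

The last assertion gives a negative answer to a question of Colliot-Thélène [V22, Question 1.5(i)]. I do not know whether "Hodge general" can be removed from Theorems B and C.

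### Method

Charles and Pirutka [CP], following Zucker and Voisin, construct integral cycles in three steps. They turn a cohomology class into a normal function using the Fano surface, lift the normal function to a family of sheaves, and take the second Chern class of that family. The lifting works because their base is a curve.

Our argument has a similar passage from normal functions to sheaves to Chern classes, with base $J$ and with the identity as normal function. A universal cycle gives a virtual family of sheaves on $J\times X$. Pairing the family with itself along $X$ gives a virtual sheaf on $J\times J$, whose *higher* Chern classes contain the divided powers of the Poincaré class. If $J$ is Hodge general, all the other terms are visibly algebraic. For an arbitrary cubic there are error terms, which we remove using the Fano surface. The final step, from the Poincaré class to the minimal class, is the integral Fourier transform as used by Beckmann and de Gaay Fortman [BGF].

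## 2. Classes on abelian varieties

A cohomology class is *algebraic* if it is the class of a cycle with integer coefficients. For a variety $T$, put
$$K(T)=\operatorname{ch}(K_0(T))\subset H^{\rm ev}(T,\mathbb Q).$$
This is a subring. The homogeneous components and Künneth components of its elements are Hodge classes.

### 2.1 Divided powers

Let $A$ be an abelian variety. Topologically $A$ is a product of circles, so the Chern character of any vector bundle on it is integral. Hence
$$K(A)\subset H^{\rm ev}(A,\mathbb Z).\tag{2.1}$$
By Grothendieck–Riemann–Roch (GRR), push-forward along a projection $A\times T\to T$ maps $K(A\times T)$ to $K(T)$.

For an integral class $v$ with components of positive even degree, put $v^{[n]}=v^n/n!$. This class is integral, because $v$ is a sum of even classes of square zero. We have $(v+w)^{[n]}=\sum v^{[i]}w^{[n-i]}$ and $(2v)^{[n]}=2^nv^{[n]}$. So divided powers are well defined modulo 2.

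If $\xi=\sum\xi_k\in K(A)$ with $\xi_k\in H^{2k}$, then every homogeneous component of the total Chern class
$$c(\xi)=\exp\Big(\sum_{k\ge1}(-1)^{k-1}(k-1)!\,\xi_k\Big)\tag{2.2}$$
is algebraic. In particular $c_2(\xi)=\xi_1^{[2]}-\xi_2$ is algebraic.

An integral class is *algebraic mod 2* if it is congruent to an algebraic class modulo $2H^*(A,\mathbb Z)$. Such classes are stable under products, pull-back and push-forward.

**Lemma 2.1.**

(a) *If $z\in H^4(A,\mathbb Z)$ is algebraic mod 2, so is every $z^{[n]}$.*

(b) *If $D$ is a divisor class and $D^{[2]}$ is algebraic mod 2, so is every $D^{[n]}$.*

*Proof.* (a) We may assume $z=\sum n_i[Z_i]$. Take $\xi=-\sum n_i\operatorname{ch}\mathcal O_{Z_i}$, so that $\xi_1=0$ and $\xi_2=-z$. By (2.1) and (2.2), $c(\xi)\equiv\exp(z)\pmod 2$.

(b) The class $(D^{[2]})^{[k]}$ is an odd multiple of $D^{[2k]}$, and $D\cdot D^{[2k]}=(2k+1)D^{[2k+1]}$. ∎

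### 2.2 The Fourier transform

Let $(J,\theta)$ be a ppav of dimension $g$ and put $H=H^1(J,\mathbb Z)$, so that $H^*(J,\mathbb Z)=\bigwedge H$. Choose a basis $a_1,\dots,a_g,b_1,\dots,b_g$ of $H$ with $\theta=\sum a_ib_i$. It is a symplectic basis for the unimodular form
$$\langle x,y\rangle=\int_J\theta^{[g-1]}xy .$$

On $J\times J$, let $\theta_1,\theta_2$ be the pull-backs of $\theta$ and let $m$ be the addition map. The Poincaré class is
$$P=m^*\theta-\theta_1-\theta_2=\sum_i(a_i\otimes b_i-b_i\otimes a_i).$$
The Fourier transform $\Phi(v)=p_{2*}(e^P\,p_1^*v)$ preserves $H^*(J,\mathbb Z)$ and $K(J)$. For $x\in H$ and homogeneous classes $v,w$, it satisfies
$$\Phi(\theta^{[k]})=\pm\theta^{[g-k]},\qquad \Phi(\theta^{[k]}x)=\pm\theta^{[g-1-k]}x,\qquad \int\Phi(v)w=\pm\int v\,\Phi(w).\tag{2.3}$$
Indeed, for $g=1$ it sends $1,\theta,a_1,b_1$ to $-\theta,1,-a_1,-b_1$, and in general it is the tensor product of $g$ such operators.

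### 2.3 Endomorphisms that factor through curves

Let $R$ be the ring of Hodge endomorphisms of $H$. Each element of $R$ is induced by an endomorphism of $J$. Write $f^\dagger$ for the adjoint of $f$ with respect to $\langle\, ,\rangle$, and $\operatorname{Tr}f$ for its trace on $H$.

For $f\in R$, the class $P_f=(f\otimes1)P$ is a divisor class, and $(f\otimes h)P=P_{fh^\dagger}$.

An integral Hodge class $\gamma\in H^{2g-2}(J,\mathbb Z)$ defines a self-adjoint $f_\gamma\in R$ by $\langle f_\gamma x,y\rangle=\int\gamma xy$. It satisfies
$$\tfrac12\operatorname{Tr}f_\gamma=\int\theta\gamma.\tag{2.4}$$

Let $I\subset R$ be the set of sums of composites $H\to H^1(C,\mathbb Z)\to H$ of morphisms of Hodge structures, where $C$ runs over curves. It is a two-sided ideal, stable under $\dagger$. The next lemma is essentially contained in [BGF] and [V22].

**Lemma 2.2.**

(a) *For a $1$-cycle $\Gamma$ on $J\times J$, there is $f\in I$ with $\int_\Gamma y\otimes x=\langle fx,y\rangle$ for all $x,y\in H$. Also $f_\gamma\in I$ whenever $\gamma$ is algebraic.*

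(b) *If $f\in I$, then every $P_f^{[n]}$ is algebraic.*

(c) *If every $P^{[n]}$ is algebraic, then $\Phi$ preserves algebraic classes and $\theta^{[g-1]}$ is algebraic. The same statement holds mod 2.*

*Proof.* (a) For maps $u,v:C\to J$ from a curve, $\int_Cu^*x\,v^*y=\langle (v^*)^\dagger u^*x,y\rangle$, and $(v^*)^\dagger u^*\in I$.

(b) By the addition formula for divided powers, we may assume $f=v\circ u$ with $u:H\to H^1(C,\mathbb Z)$ and $v:H^1(C,\mathbb Z)\to H$. Then $P_f=(v\otimes u^\dagger)P_C$ is the pull-back of the Poincaré class $P_C$ of the Jacobian $JC$ under a homomorphism $J\times J\to JC\times JC$. All divided powers of $\theta_C$ are algebraic, by Poincaré's formula. Hence so are those of $P_C=m^*\theta_C-\theta_{C,1}-\theta_{C,2}$.

(c) The kernel of $\Phi$ is $e^P=\sum P^{[n]}$, and $\Phi(\theta)=\pm\theta^{[g-1]}$. ∎

## 3. From a universal cycle to a family of sheaves

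Let $X$ be a rationally connected threefold with intermediate Jacobian $(J,\theta)$. The lattice $H^3(X,\mathbb Z)/\text{torsion}$ equals $H_1(J,\mathbb Z)$, the dual of $H$. Let $a_i^*,b_i^*$ be the dual basis. By the definition of $\theta$, this basis is symplectic for the intersection form of $X$, up to one global sign.

For a linear map $E:H\to H^{\rm odd}(J,\mathbb Q)$, write $E=E_0+E_1+\cdots$ with $E_k:H\to H^{2k+1}(J,\mathbb Q)$. Put
$$\delta(E)=\sum_i\big(E(a_i)\otimes a_i^*+E(b_i)\otimes b_i^*\big)\in H^{\rm odd}(J,\mathbb Q)\otimes H^3(X,\mathbb Q),$$
$$\xi(E)=(E\otimes E)P,\qquad \eta(E)=\sum_iE(a_i)E(b_i).$$

**Lemma 3.1.** *If $\delta(E)\in K(J\times X)$, then $\xi(E)\in K(J\times J)$ and $\eta(E)\in K(J)$.*

*Proof.* Write $\delta(E)=\operatorname{ch}\mathcal E$. On $J\times J\times X$ we have
$$\operatorname{ch}(p_{13}^*\mathcal E\cdot p_{23}^*\mathcal E)=\pm\,\xi(E)\otimes[\mathrm{pt}].$$
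GRR for the projection to $J\times J$ gives the first claim.

In $K_0(J\times X)$ we have $2\lambda^2\mathcal E=\mathcal E^2-\psi^2\mathcal E$, where $\psi^2$ is the Adams operation. Hence
$$\operatorname{ch}(\lambda^2\mathcal E)=\pm\,\eta(E)\otimes[\mathrm{pt}]-\tfrac12\operatorname{ch}(\psi^2\mathcal E).$$
The last term lies in $H^*(J,\mathbb Q)\otimes H^3(X,\mathbb Q)$, because $\psi^2$ multiplies $\operatorname{ch}_k$ by $2^k$. Its product with $\operatorname{td}(X)$ therefore has zero push-forward to $J$. GRR gives the second claim. ∎

Call $E$ **realizable** if it takes values in $H^{\rm odd}(J,\mathbb Z)$ and $\delta(E)\in K(J\times X)$. Each $E_k$ is then a morphism of Hodge structures, up to Tate twist.

Realizable maps form a group, which is stable under
$$E\mapsto\kappa E\quad(\kappa\in K(J)),\qquad E\mapsto\Phi\circ E,\qquad E\mapsto h^*\circ E\quad(h\in R).\tag{3.1}$$
Here $h^*$ is the ring endomorphism of $\bigwedge H$ extending $h$. These operations are induced on $K_0(J\times X)$ by tensor product, by the Fourier–Mukai transform relative to $X$, and by pull-back.

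**Proposition 3.2.** *If $X$ has a universal codimension 2 cycle, then there is a realizable $E$ with $E_0=1$.*

*Proof.* Let $Z=\sum n_iZ_i$ be a universal cycle. After changing its sign if necessary, the Künneth component of $[Z]$ in $H^1(J)\otimes H^3(X)$ is $\delta(1)$. Put $\mathcal E'=\sum n_i[\mathcal O_{Z_i}]$. Since $H^1(X,\mathbb Q)=H^5(X,\mathbb Q)=0$, we have
$$\operatorname{ch}\mathcal E'=\delta(E)+\tau,\qquad E_0=1,\qquad\tau\in H^{\rm ev}(J,\mathbb Q)\otimes H^{\rm ev}(X,\mathbb Q).$$
We show that $\tau\in K(J\times X)$.

The group $H^2(X,\mathbb Z)$ is algebraic because $h^{2,0}(X)=0$. The group $H^4(X,\mathbb Z)$ is algebraic by the integral Hodge conjecture for uniruled threefolds [V06]. Choose divisors and $1$-cycles that give dual bases of these groups modulo torsion. Let $k_j\in K_0(X)$ run over the corresponding combinations of structure sheaves, together with $\mathcal O_X$ and $\mathcal O_{\rm pt}$.

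The number $\chi(k_ik_j)$ vanishes when the two codimensions add up to more than 3. It is the intersection number when they add up to 3. So the matrix $(\chi(k_ik_j))$ is unimodular, and there are $k'_j\in K_0(X)$ with $\chi(k_ik'_j)=\delta_{ij}$.

The classes $\operatorname{ch}k_j'$ form a basis of $H^{\rm ev}(X,\mathbb Q)$. Write $\tau=\sum\tau_j\otimes\operatorname{ch}k'_j$. By GRR,
$$\tau_j=\operatorname{ch}\,p_{J!}(\mathcal E'\cdot p_X^*k_j)\in K(J).$$
Thus $\tau\in K(J\times X)$, and so $\delta(E)\in K(J\times X)$.

Finally, $\xi(E)$ is integral by Lemma 3.1 and (2.1). Its component of bidegree $(2k+1,1)$ is $\sum_i(E_k(a_i)\otimes b_i-E_k(b_i)\otimes a_i)$. So $E$ is integral. ∎

## 4. The Hodge general case

**Proposition 4.1.** *Let $(J,\theta)$ be a Hodge general ppav. Suppose that $E:H\to H^{\rm odd}(J,\mathbb Z)$ satisfies $E_0=1$ and $(E\otimes E)P\in K(J\times J)$. Then the minimal class is algebraic.*

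*Proof.* Put $\xi=(E\otimes E)P$. Its components $(E_k\otimes1)P$ are Hodge classes, so each $E_k$ is $Sp_{2g}$-equivariant.

For $0\le k\le g-1$, the Lefschetz decomposition shows that the standard representation occurs exactly once in $\bigwedge^{2k+1}H_{\mathbb Q}$. Therefore $E_k(x)=m_k\theta^{[k]}x$ with $m_k\in\mathbb Q$ and $m_0=1$. The class $\theta^{[k]}a_1$ is indivisible, so $m_k\in\mathbb Z$. It follows that
$$n!\,\xi_{n+1}=P\sum_{i+j=n}\binom ni m_im_j\,\theta_1^i\theta_2^j .$$
Only ordinary powers of $\theta_1$ and $\theta_2$ occur here, with integer coefficients. By (2.2),
$$c(\xi)=\exp(Pv)=\sum_rP^{[r]}v^r,$$
where $v\in\mathbb Z[\theta_1,\theta_2]$ has constant term 1. Hence
$$c_n(\xi)\in P^{[n]}+\sum_{r<n}P^{[r]}\cdot\mathbb Z[\theta_1,\theta_2].$$
By induction on $n$, every $P^{[n]}$ is algebraic. Now apply Lemma 2.2(c). ∎

**Proof of Theorem B.** The first assertion follows from Proposition 3.2, Lemma 3.1 and Proposition 4.1.

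In each of the three families, $H^3(X,\mathbb Z)$ is torsion free. The monodromy is Zariski dense in the symplectic group, by Picard–Lefschetz theory [De, §4.4]. So the intermediate Jacobian of a very general member is Hodge general; see also [V26, §3].

If such a member had a universal cycle, it would satisfy all three conditions of [V17, Theorem 1.6]. It would then have a cohomological decomposition of the diagonal, contrary to [V26, Theorem 2.7]. The assertion on $H^3_{nr}$ follows from [V15, Theorem 0.10]. ∎

**Proof of Theorem C.** If the minimal class is algebraic, then so is $\pm P\theta_2^{[g-1]}$, which is the required projector.

Conversely, suppose that $J$ is split. After transposing if necessary, some cycle $\sum n_i\Gamma_i$ on $J\times J$ acts on $H^*(J,\mathbb Z)$ as the projector $\pi$ onto $H^1$. By GRR, the operators on $H^*(J,\mathbb Z)$ with kernel in $K(J\times J)$ form a ring with unit. The kernel $\sum n_i\operatorname{ch}\mathcal O_{\Gamma_i}$ gives an element $S=\pi+N$ of this ring, where $N$ raises degrees by positive even amounts.

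The characteristic polynomial of $S$ has the form $t^r(t-1)^{2g}$. Its two factors generate the unit ideal of $\mathbb Z[t]$. Choose $p\in\mathbb Z[t]$ congruent to $0$ modulo $t^r$ and to $1$ modulo $(t-1)^{2g}$. Then $\Pi=p(S)$ is an idempotent with kernel in $K(J\times J)$, and $\Pi-\pi$ again raises degrees by positive even amounts.

On each of the stable subgroups $H^{\rm ev}$ and $H^{\ge2}$, the operator $\Pi$ is both nilpotent and idempotent, hence zero. So $\Pi=E\circ\pi$, where $E=\Pi|_H$ has $E_0=1$. The operator $\Pi\otimes\Pi$ preserves $K(J\times J)$, and $e^P\in K(J\times J)$. Therefore
$$(E\otimes E)P=(\Pi\otimes\Pi)(e^P)\in K(J\times J).$$
By Proposition 4.1, the minimal class is algebraic.

For a ppav, algebraicity of the minimal class is equivalent to being a direct summand of a product of Jacobians ([BGF]; [V22, Proposition 2.1 and Remark 2.4]). By [EGFS, Theorem 1.1], a very general ppav of dimension $g\ge4$ is therefore not split.

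Finally, [V22, Theorem 1.11 and Remark 1.12] show that a Hodge general ppav of even dimension is split if every Brauer–Severi variety over it has a universal $0$-cycle. This gives the last assertion. ∎

## 5. Every smooth cubic threefold

Let $Y$ be a smooth cubic threefold, so that $g=5$. We make no assumption on the Hodge classes of $J$.

Let $i:F\to J$ be the Abel–Jacobi map of the Fano surface of lines. By [CG], we have $i_*[F]=\theta^{[3]}$, and there is a divisor $C$ on $F$ with $i^*\theta=2C$ and $K_F=3C$ in $H^2(F,\mathbb Q)$. So $i_*C=2\theta^{[4]}$. By GRR,
$$\operatorname{ch}(i_!\mathcal O_F)=\theta^{[3]}-3\theta^{[4]}+\chi(\mathcal O_F)\theta^{[5]}.$$
Subtracting a multiple of a point and using (2.3), we obtain two elements of $K(J)$:
$$\varphi=\theta^{[3]}-3\theta^{[4]},\qquad \Phi(\varphi)\equiv\theta+\theta^{[2]}\pmod2.\tag{5.1}$$

### 5.1 Linear algebra

Define $\Lambda:H^3(J,\mathbb Z)\to H$ by $\theta^{[3]}v=\theta^{[4]}\Lambda(v)$. A check on the basis gives, for $v,w,x\in H$,
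$$\Lambda(vwx)=\langle v,w\rangle x-\langle v,x\rangle w+\langle w,x\rangle v,\qquad\Lambda(\theta x)=4x.\tag{5.2}$$

For $D\in\bigwedge^2H$, define $d_D\in\operatorname{End}(H)$ linearly in $D$ by
$$d_{vw}(x)=\langle v,x\rangle w-\langle w,x\rangle v.$$
By unimodularity, $D\mapsto d_D$ identifies $\bigwedge^2H$ with the lattice of self-adjoint endomorphisms of $H$. Divisor classes correspond to the self-adjoint elements of $R$. For self-adjoint $f$,
$$\tfrac12\operatorname{Tr}(f\,d_{vw})=\langle fv,w\rangle.\tag{5.3}$$
In particular, $(f,d)\mapsto\frac12\operatorname{Tr}(fd)$ is a perfect pairing on the lattice of self-adjoint endomorphisms.

**Lemma 5.1.**

(a) *We have $2\in I$. If $\theta^{[4]}$ is algebraic mod 2, then $I=R$.*

(b) *Every self-adjoint $f\in R$ satisfies $f\equiv\frac12\operatorname{Tr}f\pmod I$.*

(c) *Every $f\in R$ satisfies $f+f^\dagger\equiv\operatorname{Tr}f\pmod I$. If $I\ne R$, every element of $I$ has even trace.*

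*Proof.* (a) The class $2\theta^{[4]}$ is algebraic, so $2\in I$ by Lemma 2.2(a). If $\theta^{[4]}+2\gamma$ is algebraic, then $\gamma$ is a Hodge class and $1+2f_\gamma\in I$.

(b) Write $f=d_D$ with $D$ a divisor class. The curve class $\gamma=\theta^{[3]}D$ is algebraic. By (5.2) and (5.3), $f_\gamma=\frac12\operatorname{Tr}f-f$.

(c) Apply (b) to $f+f^\dagger$. If $f\in I$ and $I\neq R$, this gives $\operatorname{Tr}f\in I\cap\mathbb Z=2\mathbb Z$. ∎

### 5.2 Removing the term of degree 3

**Lemma 5.2.** *Let $G$ be realizable. If $f=G_0+\Lambda G_1\in R$ is invertible in $R/I$, then $I=R$.*

*Proof.* Let $T(v)=\Phi(\varphi v)$. For $v=v_1+v_3+\cdots$ with $v_j\in H^j(J,\mathbb Z)$, we have modulo 2
$$\varphi v\equiv\theta^{[3]}v_1+\theta^{[4]}(v_1+\Lambda v_3).$$
By (2.3),
$$Tv\equiv(v_1+\Lambda v_3)+\theta v_1 .$$
Since $\Lambda(\theta v_1)=4v_1$, a second application gives
$$T^2v\equiv(1+\theta)(v_1+\Lambda v_3).$$

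By (3.1), the map $G'=e^\theta\,T^2G$ is realizable. It satisfies $G'_0\equiv f$ and $G'_1\equiv0$ modulo 2. So $\xi=\xi(G')$ has $\xi_1\equiv P_{ff^\dagger}$ and $\xi_2\equiv0$. Since $c_2(\xi)$ is algebraic, $P_{ff^\dagger}^{[2]}$ is algebraic mod 2.

The element $ff^\dagger$ is invertible in $R/I$. Write $1=rff^\dagger+j$ with $r\in R$ and $j\in I$. Then
$$P^{[2]}=P_{rff^\dagger}^{[2]}+P_{rff^\dagger}P_j+P_j^{[2]} .$$
The first term is a pull-back of $P_{ff^\dagger}^{[2]}$. The second is a product of divisors. The third is algebraic by Lemma 2.2(b).

So $P^{[2]}$ is algebraic mod 2. By Lemmas 2.1(b) and 2.2(c), so is $\theta^{[4]}$. Lemma 5.1(a) now gives $I=R$. ∎

### 5.3 The case of even trace

**Lemma 5.3.** *Let $E$ be realizable with $E_0=1$. If $\operatorname{Tr}(\Lambda E_1)$ is even, then $I=R$.*

*Proof.* Put $q=E_1$, and define integral Hodge classes
$$s=\sum_i\big(q(a_i)b_i+a_iq(b_i)\big)\in H^4,\qquad t=\sum_iq(a_i)q(b_i)\in H^6 .$$
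Then
$$\int\theta^{[3]}s=\sum_i\big(\langle\Lambda q(a_i),b_i\rangle-\langle\Lambda q(b_i),a_i\rangle\big)=\operatorname{Tr}(\Lambda q).\tag{5.4}$$
Define $\rho\in R$ by $\theta\,s\,q(x)=\theta^{[4]}\rho(x)$. Congruences between cohomology classes in this proof are modulo 2.

*Step 1: $\rho\in I$.* Put $\alpha=(q\otimes1)P$ and $\beta=(1\otimes q)P$. The algebraic class
$$z=c_2(\xi(E))=P^{[2]}-\alpha-\beta$$
has components of bidegrees $(2,2)$, $(3,1)$ and $(1,3)$. By Lemma 2.1(a), the curve class
$$\Gamma=z^{[2]}\cdot P\cdot\theta_1\cdot\theta_2^{[3]}$$
on $J\times J$ is algebraic mod 2. Only the $(6,2)$ component of $z^{[2]}$ contributes to $\int\Gamma\cdot(y\otimes x)$, and that component is $\alpha^{[2]}$.

We claim that
$$p_{1*}\big(\alpha^{[2]}\,P\,(1\otimes\theta^{[3]}x)\big)\equiv t\,x+s\,q(x).\tag{5.5}$$
Let $u,v,w$ run over the basis $\{a_i,b_i\}$, and let a prime exchange $a_i$ and $b_i$. Then
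$$\alpha^{[2]}P\equiv\sum_{\{u,v\},\,w}q(u)q(v)w\otimes u'v'w',$$
where $\{u,v\}$ is an unordered pair of distinct elements. Take $x$ in the basis. The integral $\int\theta^{[3]}u'v'w'x$ is odd exactly when $\{u,v,w\}=\{x,a_i,b_i\}$ for some $i$ with $x\notin\{a_i,b_i\}$. Each such $i$ contributes
$$q(a_i)q(b_i)\,x+q(x)\big(q(a_i)b_i+a_iq(b_i)\big).$$
For the one remaining index $i$, this expression vanishes modulo 2, because $q(x)^2=0$. Summing over all $i$ proves (5.5).

Thus $\int\Gamma\cdot(y\otimes x)\equiv\langle(f_{\theta t}+\rho)x,y\rangle$. By Lemma 2.2(a) and the inclusion $2R\subset I$, we get $f_{\theta t}+\rho\in I$. The integer $\frac12\operatorname{Tr}f_{\theta t}=\int\theta^2t$ is even, so $f_{\theta t}\in I$ by Lemma 5.1(b). Hence $\rho\in I$.

*Step 2: a map to which Lemma 5.2 applies.* Write $\eta(E)=\theta+s+\eta_3+\cdots$ with $\eta_3\in H^6$. By Lemma 3.1 and (5.1),
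$$\kappa=\Phi(\varphi)\,\eta(E)+\varphi\in K(J).$$
Using $\theta^2\equiv0$ and $\theta\,\theta^{[2]}\equiv\theta^{[3]}$, we find
$$\kappa\equiv\theta s+\gamma+(\text{a class of degree }10),\qquad\text{where }\ \gamma=\theta\eta_3+\theta^{[2]}s+\theta^{[4]} .$$
Therefore
$$\kappa E(x)\equiv\theta s\,x+\theta^{[4]}(f_\gamma+\rho)(x).$$

The map $G=\Phi\circ(\kappa E)$ is realizable. Modulo 2 it has $G_0\equiv f_\gamma+\rho$ and $G_1(x)\equiv\Phi(\theta sx)$. By (2.3),
$$\langle\Lambda G_1x,y\rangle\equiv\int\Phi(\theta sx)\,\theta^{[3]}y\equiv\int\theta sx\cdot\theta y\equiv0 .$$
Combining this with Step 1, Lemma 5.1(b) and (2.4), we obtain
$$G_0+\Lambda G_1\equiv f_\gamma\equiv\int\theta\gamma=\int\theta^2\eta_3+3\int\theta^{[3]}s+5\pmod I .$$
By (5.4) and the hypothesis, this integer is odd. Lemma 5.2 gives $I=R$. ∎

### 5.4 Making the trace even

**Proposition 5.4.** *If there is a realizable $E$ with $E_0=1$, then $I=R$.*

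*Proof.* Suppose that $I\ne R$. Put $q=E_1$ and $\varepsilon=\Lambda q\in R$. By Lemma 5.3, $\operatorname{Tr}\varepsilon$ is odd. By Lemma 5.1(c), $\varepsilon^\dagger\equiv1+\varepsilon\pmod I$. In particular $\varepsilon$ and $\varepsilon^\dagger$ commute modulo $I$.

The self-adjoint element $\varepsilon^\dagger\varepsilon$ is congruent to $0$ or $1$ modulo $I$, by Lemma 5.1(b). By Lemma 5.2, $1+\varepsilon$ is not invertible modulo $I$, so the value is $0$. Hence
$$\varepsilon^\dagger\varepsilon\in I,\qquad(1-\varepsilon)^\dagger(1-\varepsilon)\in I.\tag{5.6}$$

Let $\mathfrak n\subset R$ be the preimage of the Jacobson radical of the finite ring $R/2R$. It is a $\dagger$-stable ideal whose elements are nilpotent modulo 2. The image of $I$ in the semisimple ring $R/\mathfrak n$ is generated by a unique central idempotent $c$, and $c^\dagger=c$.

Choose $h_0\in I$ lifting $c$, and put
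$$h_1=(1-h_0)\varepsilon,\qquad h_2=(1-h_0)(1-\varepsilon).$$
Then $h_0+h_1+h_2=1$. Since $1-c$ annihilates the image of $I$, (5.6) gives
$$h_1^\dagger h_1\in\mathfrak n,\qquad h_2^\dagger h_2\in\mathfrak n.\tag{5.7}$$
The map $E'=\sum_{j=0}^2h_j^*\circ E$ is realizable, and $E_0'=1$. We show that each $\operatorname{Tr}(\Lambda h_j^*q)$ is even. Lemma 5.3 applied to $E'$ then gives a contradiction.

For a self-adjoint endomorphism $f$ of $H$, define $\Lambda_f:\bigwedge^3H\to H$ by
$$\Lambda_f(vwx)=\langle fv,w\rangle x-\langle fv,x\rangle w+\langle fw,x\rangle v.$$
By (5.2), $\Lambda h^*q=h\,\Lambda_{h^\dagger h}\,q$ for every $h\in R$. For $h=h_0$ this element lies in $I$, so its trace is even by Lemma 5.1(c).

Now let $h$ be $h_1$ or $h_2$. The linear form $f\mapsto\operatorname{Tr}(h\Lambda_fq)$ on self-adjoint endomorphisms is integral and is a morphism of Hodge structures. By the perfect pairing (5.3), there is a self-adjoint $d\in R$ such that it equals $f\mapsto\frac12\operatorname{Tr}(df)$. Take $f=h^\dagger h$. By (5.7), $df$ is nilpotent modulo 2.

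Since $d$ and $f$ are self-adjoint for a unimodular alternating form, the matrix of $df$ is a product $MN$ of two alternating integer matrices. So, for an indeterminate $\lambda$,
$$\det(1-\lambda\,df)=\det\begin{pmatrix}\lambda M&1\\-1&-N\end{pmatrix}=p(\lambda)^2,$$
where $p\in\mathbb Z[\lambda]$ is the Pfaffian, with its sign chosen so that $p(0)=1$. The coefficient of $\lambda$ in $p$ is $-\frac12\operatorname{Tr}(df)$.

Nilpotence gives $p^2\equiv1\pmod 2$, hence $p\equiv1\pmod 2$. Thus $\operatorname{Tr}(\Lambda h^*q)=\frac12\operatorname{Tr}(df)$ is even, as required. ∎

### 5.5 Proof of Theorem A

Assume (1). Propositions 3.2 and 5.4 give $I=R$.

Assume (3) or (4). Then $\theta^{[4]}$ is algebraic mod 2, by Lemma 2.1(b) in the case of (4). So again $I=R$, by Lemma 5.1(a).

Conversely, if $I=R$, then $\Phi$ preserves algebraic classes, by Lemma 2.2(b) and (c). Applying $\Phi$ to $\theta$ and to $i_*[F]=\theta^{[3]}$ gives (3) and (4). This proves (1)⇒(3)⇔(4).

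The remaining implications are due to Voisin:

* (3)⇒(1) is proved in [V13]; see [V22, Theorem 1.15]. It rests on the lifting of normal functions over curves that also underlies [CP].
* (1)⇔(2) is [V15, Theorem 0.10].
* (3)⇔(5) is [V17, Theorem 1.7].

For very general $Y$, condition (3) fails by [EGFS, Theorem 1.3]. Hence all five conditions fail. ∎

## References

Where an arXiv number is given, statement numbers refer to the arXiv version.

[Ba] K. Banerjee, *Universal codimension two cycle on a very general cubic threefold*, arXiv:2509.06013.

[BGF] T. Beckmann, O. de Gaay Fortman, *Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties*, Compositio Math. 159 (2023).

[CG] C. H. Clemens, P. Griffiths, *The intermediate Jacobian of the cubic threefold*, Ann. of Math. 95 (1972).

[CP] F. Charles, A. Pirutka, *La conjecture de Tate entière pour les cubiques de dimension quatre*, Compositio Math. 151 (2015).

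[De] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[EGFS] P. Engel, O. de Gaay Fortman, S. Schreieder, *Matroids and the integral Hodge conjecture for abelian varieties*, arXiv:2507.15704.

[V06] C. Voisin, *On integral Hodge classes on uniruled or Calabi–Yau threefolds*, Adv. Stud. Pure Math. 45 (2006).

[V13] C. Voisin, *Abel–Jacobi map, integral Hodge classes and decomposition of the diagonal*, J. Algebraic Geom. 22 (2013).

[V15] C. Voisin, *Unirational threefolds with no universal codimension 2 cycle*, Invent. Math. 201 (2015); arXiv:1312.2122.

[V17] C. Voisin, *On the universal $CH_0$ group of cubic hypersurfaces*, J. Eur. Math. Soc. 19 (2017); arXiv:1407.7261.

[V22] C. Voisin, *Cycle classes on abelian varieties and the geometry of the Abel–Jacobi map*, arXiv:2212.03046.

[V26] C. Voisin, *On the stable birational type of Fano threefolds*, arXiv:2611.14417.
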